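\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\qed}{\hfill\ensuremath{\square}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. }
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\sh}{\sigma_{\rm h}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Tc}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Optimal Bounds for the Conductivity Equation with Arbitrarily Many Adjacent Circular Inclusions: Extremality of the Hexagonal Array}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
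The field in a composite concentrates in the gaps between nearby inclusions. We determine exactly how much energy it can carry when there are arbitrarily many circular inclusions of radius $r$ and conductivity $k>1$, and nothing is known about their positions except that all gaps are at least $\ep$. The effective conductivity of any such arrangement, in any direction, is at most that of the hexagonal array with gap $\ep$, and no other periodic arrangement attains this value. This holds for every $r$, $\ep$ and $k$, including perfect conductors and touching disks of finite conductivity. We also obtain optimal bounds for insulators, for random arrangements, and for the polarization tensor of a finite cluster. Thue's circle packing theorem is the limiting case $k\to1$.
\end{abstract}

\noindent{\footnotesize{\bf Mathematics subject classification (MSC2020): 35J25, 35B27, 74Q20, 52C15}}

\section{Introduction}

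In a densely filled fiber composite most fibers have close neighbors. If the fibers are much stiffer or much softer than the matrix, the stress in the thin layers between them can be very large \cite{bab}. In anti-plane shear, as in electrostatics, the stress is the gradient of a solution to the conductivity equation. One wants to control it knowing only the material parameters, the size of the inclusions, and the smallest distance $\ep$ between them.

Suppose that the inclusions are disks of radius $r$ and conductivity $k$, that the matrix has conductivity $1$, and that the disks are at least $\ep$ apart. Their number and positions are otherwise arbitrary. The problem is to find the largest energy that a unit applied field can produce, and the arrangement which produces it.

A single gap is well understood. At finite contrast the gradient is bounded independently of $\ep$ \cite{LV,LN}. For $k=0$ and $k=\infty$ it is generically of order $\ep^{-1/2}$ in the plane \cite{AKL,Y}, and the rates in higher dimensions were found in \cite{BLY,DLY}. Kang, Lim and Yun \cite{KLY} showed that for two disks the solution is an explicit singular function, multiplied by an explicit intensity factor, plus a function with bounded gradient. See \cite{DY} for a recent survey. When there are many inclusions, the intensity in each gap depends on the whole arrangement, and these results do not determine it.

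For many inclusions there have been two approaches. The network approximation \cite{BK,BN}, which goes back to Keller \cite{K63}, expresses the energy for $k=\infty$ through a discrete problem, asymptotically as the gaps close. The second approach gives bounds at a fixed distance. It includes the method of security spheres \cite{KRM,TR} and the bounds of Bruno \cite{Bruno}, who used the distance between particles to locate the singularities of the effective conductivity as a function of $k$. For disks with area fraction $f$, the security bound on the effective conductivity $\sigma^*$ reads
\be\label{security}
\sigma^*\le \Big(1+\frac{2\kappa f}{1-\kappa\,(2r/(2r+\ep))^2}\Big)I,\qquad \kappa=\frac{k-1}{k+1}.
\ee
For dense perfect conductors this is of order $\ep^{-1}$, while dense arrays have conductivity of order $\ep^{-1/2}$. To our knowledge, the best possible bound for equal disks with a given gap has not been found before.

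The purpose of this paper is to find it. Let $\sh=\sh(k,r,\ep)$ be the effective conductivity of the hexagonal array with gap $\ep$ and conductivity $k>1$. We prove that
\be\label{intro}
\sh^{-1}I\le\sigma^*\le\sh I
\ee
for every arrangement with gaps at least $\ep$ and with conductivities between $1/k$ and $k$. Both bounds are attained by hexagonal arrays, and by no other periodic arrangement of the centers. No parameter is assumed to be small or large.

The proof does not use a formula for $\sh$. We cut the plane into triangles and circular sectors, as in Rogers' proof of Thue's theorem \cite{Rogers,Hales}, and build a trial potential on each piece from the exact potential of the hexagonal array. The main point is to compare energies without any loss. On a triangle we do this by truncating the hexagonal potential for a rotated applied field along an equipotential, and its conjugate along a field line. This reduces the energy inequality to two sign conditions on the hexagonal field. We prove them by counting critical points and by the maximum principle. The use of quasiconformal maps to count critical points is standard for planar elliptic equations; see \cite{AM,AN}.

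If the area fraction is fixed instead of the gap, the hexagonal array is expected to \emph{minimize} the conductivity; see \cite{Kozlov,MR}. That is a different problem and is not settled here. Our bounds concern the energy, not the pointwise size of the gradient.

Section 2 states the result for periodic conducting arrangements. Section 3 establishes the properties of the hexagonal field, and Section 4 contains the trial potential and the proof of the main theorem. Finite clusters and non-periodic arrangements are treated in Section 5, and insulators in Section 6.

\section{Periodic problem--conducting case}

Fix $r>0$, $\ep\ge0$ and $1<k\le\infty$, with $(k,\ep)\ne(\infty,0)$. Put
$$
d=2r+\ep,\qquad R=d/\sqrt3 .
$$
A nonempty set $X\subset\RR^2$ is \emph{admissible} if distinct points of $X$ are at least $d$ apart. Let
$$
\sigma_X=\begin{cases}k&\mbox{on }\bigcup_{c\in X}B(c,r),\\ 1&\mbox{elsewhere},\end{cases}
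\qquad\quad \Om_X=\bigcup_{c\in X}B(c,R).
$$
If a conductivity $\sigma$ is periodic with respect to some lattice with cell $Y$, its effective conductivity is the symmetric matrix given by
\be\label{eff}
e\cdot\sigma^*(\sigma)e=\inf_{w\in H^1_{\rm per}(Y)}\frac1{|Y|}\int_Y\sigma|e+\nabla w|^2 .
\ee
We use the convention $\infty\cdot0=0$, so that for $k=\infty$ the potential is constant on each disk. For periodic $X$ let $\varrho_X\in(0,1]$ be the area fraction of $\Om_X$. The cell may have any shape and may contain any number of disks.

For the hexagonal lattice with spacing $d$ we have $\varrho_X=1$, and by symmetry $\sigma^*=\sh I$ for a number $\sh\in(1,\infty)$. The main theorem is the following.

\begin{thm}\label{main}
For every periodic admissible set $X$,
\be\label{mainineq}
\sigma^*(\sigma_X)\le\big(1+(\sh-1)\varrho_X\big)I\le\sh I .
\ee
If $e\cdot\sigma^*(\sigma_X)e=\sh$ for one unit vector $e$, then $X$ is a hexagonal lattice with spacing $d$. Moreover, for every $\varrho\in[0,1]$ there are periodic admissible sets $X_n$ with $\varrho_{X_n}\to\varrho$ and $\sigma^*_{11}(\sigma_{X_n})\to1+(\sh-1)\varrho$.
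\end{thm}

We comment on the statement before turning to the proof. For $k=\infty$ the quantity $e\cdot\sigma^*e$ is the mean square of the field. So the largest possible mean square field is exactly $\sh$. This number can be computed by Rayleigh's method \cite{PMM}, and $\sh\sim\sqrt3\,\pi\sqrt{r/\ep}$ as $\ep/r\to0$ \cite{K63,BN}. The first inequality in \eqref{mainineq} is also a stability estimate: if $e\cdot\sigma^*e\ge\sh-\delta$, then the disks $B(c,R)$ cover the plane except for a fraction $\delta/(\sh-1)$.

Let $f$ and $f_{\rm h}$ be the area fractions of the inclusions for $X$ and for the hexagonal array. As $k\to1$ we have $\sigma^*=(1+(k-1)f)I+O((k-1)^2)$, so \eqref{mainineq} gives $f\le f_{\rm h}$, which is Thue's theorem. In the other direction, $\varrho_X\le\frac{2\pi}{3\sqrt3}f/f_{\rm h}<1.21f/f_{\rm h}$, and the sets $X_n$ constructed below have $f/f_{\rm h}\to\varrho$. Hence, when $f$ is prescribed as well, the theorem determines the largest value of $e\cdot\sigma^*e-1$ up to a factor $1.21$.

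The theorem comes from a local statement. For $c\in X$ let $C_c$ be the intersection of $B(c,R)$ with the Voronoi cell of $c$. Up to null sets, the cells $C_c$ partition $\Om_X$.

\begin{prop}\label{trial}
For every admissible set $X$ there is a map $\Phi\in H^1_{\rm loc}(\RR^2;\RR^2)$ such that $\Phi(z)=z$ outside $\Om_X$, $|\Phi(z)-z|\le2R$ everywhere, and
\be\label{cell}
\int_{C_c}\sigma_X|\nabla(e\cdot\Phi)|^2\le\sh|C_c|
\ee
for every $c\in X$ and every unit vector $e$. The map $\Phi$ commutes with the translations that preserve $X$.
\end{prop}

By scaling we assume from now on that $d=1$, so that $R=1/\sqrt3$ and $r\le1/2$.

\section{The field of the hexagonal array}

In this section $r<1/2$ and $1<k<\infty$. We identify $\RR^2$ with $\CC$, and write $z=x+iy$, $a\cdot b=\Re(\bar ab)$ and $a\times b=\Im(\bar ab)$. Let $\Lambda=\ZZ+e^{i\pi/3}\ZZ$ and $\sigma=\sigma_\Lambda$. Let $U=U_1+iU_2$ and $V=V_1+iV_2$ be the solutions to
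$$
\nabla\cdot\sigma\nabla U=0,\qquad\nabla\cdot\sigma^{-1}\nabla V=0\quad\mbox{in }\CC
$$
such that $U-z$ and $V-z$ are $\Lambda$-periodic and vanish at $0$. They are Lipschitz, and smooth up to the circles from either side. The potential for the applied field $e$ is $e\cdot U$. The rotated current $i\sigma\nabla(e\cdot U)$ is a periodic gradient with mean $\sh ie$, and its potential solves the equation for $\sigma^{-1}$. Therefore
\be\label{conj}
i\sigma\nabla(e\cdot U)=\sh\nabla(e\times V).
\ee

The isometries preserving $\Lambda$ form the group generated by the reflections in the sides of the closed triangle $T$ with vertices
$$
O=0,\qquad Q=\tfrac12,\qquad P=Re^{i\pi/6},
$$
and $T$ is a fundamental domain. We call the axes of the reflections in this group \emph{mirrors}. By uniqueness $U$ and $V$ commute with the group, so they map each mirror into itself. By the maximum principle in the strip between two parallel mirrors, they also preserve each closed half-plane bounded by a mirror. In particular they map $T$, and each side of $T$, into itself. So
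\be\label{pq}
U(se^{i\pi/6})=p(s)e^{i\pi/6},\qquad V(se^{i\pi/6})=q(s)e^{i\pi/6},\qquad0\le s\le R,
\ee
where $p$ and $q$ take values in $[0,R]$ and fix $0$ and $R$.

Let $T'$ be the reflection of $T$ in the line $x=1/2$, and let $\Tc=T\cup T'$. This is the triangle with vertices $0,1,P$. The aim of this section is the following proposition. It says in which direction $V$ and $U$ deflect the rays issuing from $O$ and from $P$, respectively.

\begin{prop}\label{deflect}
We have
\be\label{N1}
z\times V(z)\ge0\quad\mbox{in }\Tc,
\ee
\be\label{N2}
(z-P)\times(U(z)-P)\ge0\quad\mbox{in }T'.
\ee
\end{prop}

Put $T_+=T\cap\{|z|\ge r\}$ and $T_-=T\cap\{|z|\le r\}$. In each phase define the holomorphic functions
$$
F=\p_zU,\qquad G=\overline{\p_{\bar z}U},\qquad K=z^2G/r^2 .
$$
On $T_\pm$ they are understood as the limits from the corresponding side. By \eqref{conj}, the derivatives in the direction of a unit vector $\tau$ are
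\be\label{dir}
\p_\tau U=\tau\big(F+\overline{\tau^2G}\big),\qquad
\p_\tau V=\frac{\sigma}{\sh}\,\tau\big(F-\overline{\tau^2G}\big).
\ee
On a mirror with direction $\tau$, the functions $F$ and $\tau^2G$ are real. Hence $F$ is real on $\p T$, $G$ is real on $OQ$ and $QP$, and $K$ is real on $OQ$ and $OP$. A rotation of the group through the angle $\psi$ leaves $F$ invariant and multiplies $G$ by $e^{-2i\psi}$. Hence $G(P)=0$ and $F(z)=F(P)+O(|z-P|^3)$.

The transmission conditions say that
\be\label{trans}
F-\overline K\quad\mbox{and}\quad\sigma(F+\overline K)\quad\mbox{are continuous across }|z|=r.
\ee
Equivalently, with $|_+$ and $|_-$ denoting limits from outside and inside,
\be\label{trans2}
2F|_+=(k+1)F|_-+(k-1)\overline K|_-,\qquad 2\overline K|_+=(k-1)F|_-+(k+1)\overline K|_- .
\ee

Both $\p_zU=F$ and $\p_zV=\sigma F/\sh$ have mean $1$. By the mean value property, $\sh-1=(k-1)f_{\rm h}F(0)$. The harmonic mean bound $\sh^{-1}\le1-f_{\rm h}+f_{\rm h}/k$ then gives
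\be\label{F0}
F(0)\ge\sh/k>0 .
\ee

We begin by showing that the field takes no value parallel to the applied field more than twice.

\begin{lem}\label{count}
Let $|e|=1$ and $\lambda\in\RR$. The function $F+e^2G-\lambda$ has at most two zeros modulo $\Lambda$, counted with multiplicity, outside the closed disks.
\end{lem}

\pf Define $u_0=e\cdot z$ outside the disks, and
$$
u_0=e\cdot c+e\cdot(z-c)\Big(\frac{k+1}{2k}+\frac{k-1}{2k}\,\frac{r^2}{|z-c|^2}\Big)\quad\mbox{in }B(c,r),\quad c\in\Lambda.
$$
Then $\nabla\cdot\sigma\nabla u_0=0$ in $\CC\setminus\Lambda$, and there is no flux out of the points of $\Lambda$. So $w=e\cdot U-\lambda u_0$ has a single-valued conjugate $\tilde w$ in $\CC\setminus\Lambda$, defined by $\nabla\tilde w=i\sigma\nabla w$. The function $W=w+i\tilde w$ is nonconstant and has a periodic gradient. Outside the disks it is holomorphic, with
$$
W'=2\p_zw=\bar e\,(F+e^2G-\lambda).
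$$
In each disk $W=\Re\phi+ik\Im\phi$, where $\phi$ is holomorphic except for a simple pole at the center when $\lambda\ne0$. Thus $\p_{\bar z}W=\mu\,\p_zW$, where $\mu$ is periodic, vanishes outside the disks, and satisfies $|\mu|\le(k-1)/(k+1)$.

By the measurable Riemann mapping theorem \cite[Chapter 5]{AIM} there is a quasiconformal homeomorphism $\chi$ of $\CC$ with Beltrami coefficient $\mu$ and $\chi(0)=0$, and $W\circ\chi^{-1}$ is holomorphic off $\chi(\Lambda)$. Since $\mu$ is periodic, $\chi$ conjugates the translations by $\Lambda$ to the translations by the lattice $\chi(\Lambda)$. If $\lambda\ne0$, then near each center $W$ is injective and tends to infinity, so $W\circ\chi^{-1}$ has simple poles. Its derivative is therefore an elliptic function of order two. If $\lambda=0$, the derivative is a nonzero constant. In both cases it has at most two zeros per period. Since $\chi$ is conformal outside the closed disks, the lemma follows. \qed

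\begin{lem}\label{outside}
In $T_+$ we have
\be\label{cone}
\begin{aligned}
\Im(e^{i\psi}G)&\ge|\Im F|&&\mbox{for }\ \pi/3\le\psi\le\pi,\\
\Im(e^{i\psi}G)&\le-|\Im F|&&\mbox{for }-2\pi/3\le\psi\le0 .
\end{aligned}
\ee
In particular $G\ge0$ on $QP$.
\end{lem}

\pf Let $e$ be one of $1$, $i$, $e^{i\pi/6}$, $ie^{i\pi/6}$. The lines $\RR e$ and $\RR ie$ are mirrors, and reflection in either of them conjugates the function $F+e^2G$. Suppose that this function had a real value $\lambda$ at an interior point of $T_+$. It would have the same value at the three images of that point under these reflections and their product. The four points are distinct modulo $\Lambda$, because $T$ is a fundamental domain. This contradicts Lemma \ref{count}. Hence none of the four functions
$$
\Im F\pm\Im G,\qquad\Im F\pm\Im(e^{i\pi/3}G)
$$
vanishes in the interior of $T_+$, which is connected.

To find their signs, write $G'(P)=i\gamma$. The number $\gamma$ is real because $G$ is real on $QP$. It is not zero, since otherwise $F+G-F(P)$ would have double zeros at $P$ and at $-P$, which are distinct modulo $\Lambda$. On the bisector $z=P+te^{4\pi i/3}$ of $T$ we have $G=\gamma te^{-i\pi/6}+O(t^2)$ and $\Im F=O(t^3)$. So, with $\eta=\operatorname{sign}\gamma$,
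$$
\eta\Im G\le-|\Im F|,\qquad\eta\Im(e^{i\pi/3}G)\ge|\Im F|\quad\mbox{in }T_+ .
$$
In particular $\eta G$ lies in the sector $-\pi/3\le\arg\le0$. It follows that $\eta\Re K|_+\ge0$ on the arc $T\cap\{|z|=r\}$, and by symmetry on the whole circle. By \eqref{trans2} and \eqref{F0}, the mean of $K|_+$ over the circle is $(k-1)F(0)/2>0$. Hence $\eta=1$.

This proves the first line of \eqref{cone} for $\psi=\pi/3$ and $\psi=\pi$. For intermediate $\psi$ we have $e^{i\psi}=a\,e^{i\pi/3}+b\,e^{i\pi}$ with $a,b\ge0$ and $a+b\ge1$, so the first line holds in general. The second line is the first with $\psi$ replaced by $\psi+\pi$. \qed

\begin{lem}\label{inside}
We have $\Im K\ge|\Im F|$ in $T_+$, and $\Im K\ge\Im F\ge0$ in $T_-$.
\end{lem}

\pf By \eqref{trans} and the Cauchy--Riemann equations, $\Im(K+F)$ solves $\nabla\cdot\sigma\nabla w=0$ in $T$, and $\sigma\Im(K-F)$ solves $\nabla\cdot\sigma^{-1}\nabla w=0$ in $T$. Both vanish on $OQ$ and $OP$. On $QP$ both are equal to $yG/r^2\ge0$. The maximum principle gives $\Im K\ge|\Im F|$ in $T_+$ and in $T_-$.

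Now consider the function equal to $(k+1)F$ in $T_-$ and to $2F(z)-(k-1)\overline{K(r^2/\bar z)}$ in $T_+$. By \eqref{trans2} it is continuous, and hence holomorphic, in $T$. Its imaginary part vanishes on $OQ$ and $OP$, and equals $(k-1)\Im K(r^2/\bar z)\ge0$ on $QP$. So $\Im F\ge0$ in $T_-$. \qed

\begin{lem}\label{sides}
The following inequalities hold on the sides of $T$:
\begin{itemize}
\item[\rm(i)] $V_2\ge y$ on $QP$;
\item[\rm(ii)] $U_1\le x$ on $OQ$;
\item[\rm(iii)] $q(s)\ge s$ for $0\le s\le r$.
\end{itemize}
\end{lem}

\pf (i) By \eqref{cone}, $\Im(F+G)\le0$ in $T_+$, with equality on $OQ$ and $QP$. By the Cauchy--Riemann equations, $F+G$ is nonincreasing along the path that goes from $r$ to $Q$ and then to $P$. On $QP$ we have $\sh\p_yV_2=F+G$. So $V_2$ is concave there, and it agrees with $y$ at both ends. This proves (i). It also shows that $(F+G)(Q)\ge\sh>1$.

(ii) On $[r,1/2]$ we have $\p_xU_1=F+G\ge1$, and $U_1(1/2)=1/2$. So $U_1\le x$ on this interval. For $0<x\le r$,
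$$
\frac{U_1(x)}x=\frac1x\int_0^xF+\frac1x\int_0^xG,
$$
and it suffices to show that both averages are nondecreasing. The first one is, because $\Im F\ge0$ in $T_-$ implies that $F$ is nondecreasing on $[0,r]$.

For the second, write $K(z)=\phi((z/r)^6)$. The function $\phi$ is holomorphic in the unit disk, real on the real axis, and zero at $0$. By Lemma \ref{inside} it has nonnegative imaginary part in the upper half-disk. Robertson's representation \cite{Rob} of such functions gives a nonnegative measure $m$ with
$$
\frac{\phi(t)}t=\int_{-1}^1\frac{dm(\xi)}{1-2\xi t+t^2}.
$$
Since $(1+t)^2/(1-2\xi t+t^2)$ is nondecreasing in $t\in(0,1)$, we get $0\le\phi(t')/t'\le4\phi(t)/t$ for $0<t'<t<1$. As $G(x)=(x/r)^4\phi(t)/t$ with $t=(x/r)^6$, this means that $0\le G(x')\le4(x'/x)^4G(x)$ for $0<x'<x<r$. Hence $x^{-1}\int_0^xG\le\frac45G(x)\le G(x)$, and the second average is nondecreasing.

(iii) In $T_-$ the functions $K$ and $K-F$ have nonnegative imaginary parts, which vanish on $OP$. So both are nonincreasing along $OP\cap T_-$ as $s$ increases. Thus $K\le0$ and $F-K\ge F(0)$ there. By \eqref{dir} and \eqref{F0},
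$$
q'(s)=\frac k{\sh}\Big(F-\frac{r^2}{s^2}K\Big)\ge\frac k{\sh}(F-K)\ge1 .
$$
This proves (iii). \qed

\medskip\noindent{\sl Proof of Proposition \ref{deflect}}. We use two elementary facts. First, for a harmonic map $W$ and a point $c$,
\be\label{lap}
\Delta\big[(z-c)\times(W-c)\big]=4\Im\p_zW .
\ee
Second, every $z\in T$ satisfies $z\cdot(P-z)\ge0$ and $z\cdot(1-z)\ge0$, since $T$ lies in the disks with diameters $[0,P]$ and $[0,1]$. So $|z|$ increases when $z$ moves straight toward $P$ or toward $1$. In particular, a segment from a point of $T_+$ toward either of these points stays in $T_+$ as long as it is in $T$.

\smallskip
{\sl Step 1: proof of \eqref{N2}.} By reflection we must show that $A:=(z-P)\times(U-P)\le0$ in $T$. Let $z=P+t\tau\in T_+$ with $t>0$ and $|\tau|=1$. Then $\tau^2=e^{i\psi}$ with $\pi/3\le\psi\le\pi$. By \eqref{dir} and \eqref{cone},
$$
\p_\tau\big(\tau\times(U-P)\big)=\Im F-\Im(\tau^2G)\le0
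$$
on the segment from $P$ to $z$. Since $U(P)=P$, we get $A\le0$ in $T_+$.

In $T_-$ the function $A$ is subharmonic, by \eqref{lap} and Lemma \ref{inside}. It is nonpositive on the arc and zero on $OP$. On $OQ$ it equals $(U_1-x)\Im P$, which is nonpositive by Lemma \ref{sides}(ii). So $A\le0$ in $T_-$.

\smallskip
{\sl Step 2: proof of \eqref{N1} in $T$.} In $T_-$, with $\tau=z/|z|$, Lemma \ref{inside} gives
$$
\p_\tau(\tau\times V)=\frac k{\sh}\Big(\Im F+\frac{r^2}{|z|^2}\Im K\Big)\ge0 .
$$
Hence $z\times V\ge0$ in $T_-$. In $T_+$ we have $\p_{\bar z}V=-\overline G/\sh$, and so
$$
\Delta\Im\frac Vz=\Im\frac{4\overline G}{\sh z^2}=-\frac{4r^2\Im K}{\sh|z|^4}\le0 .
$$
The function $\Im(V/z)=|z|^{-2}z\times V$ is nonnegative on the arc and zero on $OQ$ and $OP$. On $QP$ we have $z\times V=(V_2-y)/2\ge0$ by Lemma \ref{sides}(i). So $z\times V\ge0$ in $T_+$.

\smallskip
{\sl Step 3: proof of \eqref{N1} in $T'$.} By reflection we must show that $Z:=(z-1)\times(V-1)\le0$ in $T$. On $QP$ we have $Z=-z\times V\le0$. Let $z=1+t\tau\in T_+$ with $t>0$ and $|\tau|=1$. Then $\tau^2=e^{i\psi}$ with $-\pi/3\le\psi\le0$. By \eqref{dir} and \eqref{cone},
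$$
\p_\tau\big(\tau\times(V-1)\big)=\sh^{-1}\big(\Im F+\Im(\tau^2G)\big)\le0
$$
on the part of the segment from $1$ to $z$ that lies between $QP$ and $z$. So $Z\le0$ in $T_+$.

In $T_-$ the function $Z$ is subharmonic, by \eqref{lap} and Lemma \ref{inside}. It is nonpositive on the arc and zero on $OQ$. On $OP$ it equals $-(q(s)-s)/2$, which is nonpositive by Lemma \ref{sides}(iii). So $Z\le0$ in $T_-$. \qed

\section{Construction of the trial potential}

We continue to assume $r<1/2$ and $k<\infty$ until the end of the proof of Proposition \ref{trial}. Let $\sigma_0(s)=k$ for $s<r$ and $\sigma_0(s)=1$ for $s\ge r$. Set
\be\label{ab}
\alpha=\sh\int_0^Rq\,p'\,ds,\qquad\beta=\sh R^2-\alpha .
\ee
By \eqref{conj}, $\sigma|\nabla U_2|^2=\sh\nabla V_1\times\nabla U_2$. On $OQ$ we have $U_2=0$, and on $QP$ we have $V_1=1/2$. Green's formula and \eqref{pq} therefore give
\be\label{E2}
\int_T\sigma|\nabla U_2|^2=\sh\oint_{\p T}V_1\,dU_2=\frac{\sqrt3}4\,\beta .
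\ee

For $0<\theta\le\pi/6$ let $T_\theta$ be the right triangle with vertices $0$, $R\cos\theta$ and $Re^{i\theta}$. Thus $T_{\pi/6}=T$.

\begin{lem}\label{triangle}
There is a Lipschitz map $w=w_1+iw_2$ on $T_\theta$ with $|w|\le R$ such that
$$
w(se^{i\theta})=p(s)e^{i\theta},\qquad w_1=R\cos\theta\ \mbox{ on }\{x=R\cos\theta\},\qquad w_2=0\ \mbox{ on }\{y=0\},
$$
and
\be\label{tri}
\int_{T_\theta}\sigma_0(|z|)|\nabla w_1|^2\le\alpha\sin\theta\cos\theta,\qquad
\int_{T_\theta}\sigma_0(|z|)|\nabla w_2|^2\le\beta\sin\theta\cos\theta .
\ee
\end{lem}

\pf {\sl The first component.} Put $\ell=R\cos\theta$ and $e=e^{i(\pi/6-\theta)}$. The rotated triangle $S=eT_\theta$ has vertices $0$, $\ell e$ and $P$. It lies in $\Tc$, and its side $[\ell e,P]$ lies in $T'$. Let
$$
u=e\cdot U,\qquad v=e\times V,\qquad\hat u=\min(u,\ell),\qquad v^+=\max(v,0),
$$
and define $w_1(z)=\hat u(ez)$. Since $U(\Tc)\subset\Tc$, we have $0\le w_1\le\ell$.

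On $OP$ we have $u=p\cos\theta\le\ell$ and $v=q\sin\theta\ge0$. A point of $[\ell e,P]$ has the form $z=P-tie$ with $t\ge0$, and at such a point \eqref{N2} reads $t(u-\ell)\ge0$. So $\hat u=\ell$ on $[\ell e,P]$, and $w_1$ has the required boundary values.

For $z\in S$ we have $V(z)\in\Tc$. By \eqref{N1}, either $V(z)=0$ or $\pi/6\ge\arg V(z)\ge\arg z\ge\arg e$. Hence $v\ge0$ in $S$.

By \eqref{conj}, $\sigma|\nabla u|^2=\sh\nabla u\times\nabla v$. It follows that $\sh\nabla\hat u\times\nabla v^+$ is nonnegative almost everywhere, and equals $\sigma|\nabla\hat u|^2$ almost everywhere on $\{v\ge0\}$. (On $\{v=0\}$ both $\nabla v$ and $\nabla u$ vanish almost everywhere.) Since $\sigma_0(|z|)\le\sigma(z)$,
$$
\int_S\sigma_0(|z|)|\nabla\hat u|^2\le\sh\int_\Tc\nabla\hat u\times\nabla v^+=-\sh\oint_{\p\Tc}v^+\,d\hat u .
$$
The side $[0,1]$ of $\Tc$ is mapped into itself by $V$, so $v^+=0$ there. The side $[P,1]$ is mapped into itself by $U$, and $e\cdot(1-P)>0$, so $\hat u=\ell$ there. Only the side from $P$ to $O$ contributes, and its contribution is $\sh\sin\theta\cos\theta\int_0^Rqp'\,ds$. This is the first inequality in \eqref{tri}.

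\smallskip
{\sl The second component.} We use the linear map of $T_\theta$ onto $T$,
$$
L(x,y)=\Big(\frac{\sqrt3\,x}{2\cos\theta},\frac y{2\sin\theta}\Big),
$$
and define $w_2=2\sin\theta\,U_2\circ L$. Then $0\le w_2\le R\sin\theta$, and $w_2$ has the required boundary values. The quantity $|Lz|^2-|z|^2$ is nondecreasing in $y\ge0$ and vanishes on the hypotenuse. So $|Lz|\le|z|$ in $T_\theta$, and $\sigma_0(|z|)\le\sigma(Lz)$. Moreover,
$$
\p_xw_2=\sqrt3\tan\theta\,(\p_xU_2)\circ L,\qquad\p_yw_2=(\p_yU_2)\circ L,
$$
and $\sqrt3\tan\theta\le1$. Since $\det L^{-1}=\frac4{\sqrt3}\sin\theta\cos\theta$, the second inequality in \eqref{tri} follows from \eqref{E2}. \qed

\medskip
The corresponding estimate for sectors is as follows.

\begin{lem}\label{sector}
We have
$$
\int_0^R\sigma_0\,(p')^2s\,ds\le\alpha,\qquad\int_0^R\sigma_0\,\frac{p^2}s\,ds\le\beta .
$$
\end{lem}

\pf Let $\tau=e^{i\pi/6}$. On $OP$, \eqref{dir} gives $\p_{i\tau}V=(\sigma_0p'/\sh)\,i\tau$. Since $V$ preserves the two half-planes bounded by $\RR\tau$, we have $p'\ge0$. By \eqref{N1}, $z\times V$ is nonnegative in $T$ and zero on $OP$. Hence on $OP$
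$$
0\ge\p_{i\tau}(z\times V)=-q+s\sigma_0p'/\sh .
$$
Multiplying by $\sh p'$ and integrating gives the first inequality.

The vertical segment in $T$ that ends at $s\tau$ has length $s/2$. On it $\sigma\ge\sigma_0(s)$, and $U_2$ goes from $0$ to $p(s)/2$. By the Cauchy--Schwarz inequality, the integral of $\sigma(\p_yU_2)^2$ over this segment is at least $\sigma_0(s)p(s)^2/(2s)$. Integrating with respect to $x=\sqrt3\,s/2$ and using \eqref{E2} gives the second inequality. \qed

\medskip\noindent{\sl Proof of Proposition \ref{trial}}. We first recall the shape of the cells \cite{Rogers,Hales}. Suppose that three points of $X$ lie in a closed disk of radius $R$. None of them is the center of that disk, since $R<1$. If two of them are at distances $\rho_1,\rho_2$ from the center and subtend an angle at most $2\pi/3$, then their squared distance is at most $\rho_1^2+\rho_2^2+\rho_1\rho_2\le1$. It follows that all three points lie on the boundary circle and form an equilateral triangle of side $1$.

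Now fix $c\in X$. Each other center $c'$ with $|c-c'|<2R$ cuts a circular segment from $B(c,R)$, along the common chord of the two circles. This chord subtends an angle $2\theta$ at $c$, where $2R\cos\theta=|c-c'|\ge1$, so $\theta\le\pi/6$. By the preceding paragraph, different segments do not overlap. Hence $C_c$ is a finite union of isosceles triangles and circular sectors with vertex $c$. In $C_c$ we have $\sigma_X(z)=\sigma_0(|z-c|)$.

Outside $\Om_X$ put $\Phi(z)=z$. On a sector put
$$
\Phi(c+se^{i\varphi})=c+p(s)e^{i\varphi}.
$$
On a triangle with half-angle $\theta$ and axis $n=(c'-c)/|c'-c|$, put
$$
\Phi(c+n\zeta)=c+n\,w(\zeta),
$$
where $w$ is the map of Lemma \ref{triangle}, extended by $w(\bar\zeta)=\overline{w(\zeta)}$.

These definitions agree on the radii that separate the pieces. They agree on the arcs because $p(R)=R$. On the two triangles that share a chord, the two maps are mirror images of each other and send the chord into its own line, so they agree on the chord. Thus $\Phi$ is locally Lipschitz. It satisfies $|\Phi(z)-z|\le2R$ and commutes with the translations that preserve $X$.

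Measure the polar angle $\varphi$ at $c$ from the direction $e$. We claim that a piece $\Pi$ of $C_c$ which occupies the angular interval $J$ satisfies
\be\label{piece}
\int_\Pi\sigma_X|\nabla(e\cdot\Phi)|^2\le\sh|\Pi|+\frac{\alpha-\beta}2\int_J\cos2\varphi\,d\varphi .
\ee
For a sector, Lemma \ref{sector} bounds the left side by $\int_J(\alpha\cos^2\varphi+\beta\sin^2\varphi)\,d\varphi$. This equals the right side, because $\alpha+\beta=\sh R^2$ and $|\Pi|=R^2|J|/2$.

For a triangle, let $J=[\varphi_0-\theta,\varphi_0+\theta]$. The product $\nabla w_1\cdot\nabla w_2$ is odd with respect to the axis, so its contribution vanishes. By \eqref{tri} the left side of \eqref{piece} is at most
$$
\sin2\theta\,(\alpha\cos^2\varphi_0+\beta\sin^2\varphi_0)=\frac{\sh R^2}2\sin2\theta+\frac{\alpha-\beta}2\sin2\theta\cos2\varphi_0 .
$$
This again equals the right side, because $|\Pi|=\frac12R^2\sin2\theta$ and $\int_J\cos2\varphi\,d\varphi=\sin2\theta\cos2\varphi_0$.

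The intervals $J$ partition the circle. Summing \eqref{piece} over the pieces therefore cancels the last term and gives \eqref{cell}.

It remains to treat the cases $k=\infty$ and $r=1/2$. Choose $1<k_n<\infty$ and $r_n<1/2$ nondecreasing, with limits $k$ and $r$. Let $\sigma_n$ and $\Phi_n$ be the corresponding conductivities and maps for the same set $X$. Effective conductivity is monotone in the coefficient, so
$$
\int_{C_c}\sigma_m|\nabla(e\cdot\Phi_n)|^2\le\sh|C_c|\quad\mbox{for }m\le n .
$$
A subsequence of $\Phi_n$ converges weakly in $H^1_{\rm loc}$ to a map $\Phi$. Letting $n\to\infty$ and then $m\to\infty$ gives \eqref{cell}. The other properties pass to the limit. \qed

\medskip
The same compactness argument, applied to the minimizers in \eqref{eff}, shows that $\sigma^*(\sigma_X)$ for $k=\infty$ is the increasing limit of its values for finite $k$.

\medskip\noindent{\sl Proof of Theorem \ref{main}}. Take $w=e\cdot(\Phi(z)-z)$ in \eqref{eff}. The mean energy is at most $\sh\varrho_X+(1-\varrho_X)$, which proves \eqref{mainineq}.

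Suppose that $e\cdot\sigma^*e=\sh$. Then $\varrho_X=1$, since $\sh>1$. All but finitely many points on the arc of a sector are at distance greater than $R$ from every other center, so a sector would be adjacent to an uncovered open set. Hence there are no sectors, and each endpoint of a chord is at distance $R$ from three centers. These centers form an equilateral triangle of side $1$. So every point of $X$ has six neighbors at distance $1$, forming a regular hexagon, and $X$ is a hexagonal lattice.

For the last assertion let $H\in\frac{\sqrt3}2\mathbb N$ and $H'\ge H+2$. Let $X$ consist of $\Lambda\cap\{0\le y\le H\}$ and its translates by $iH'\ZZ$. Then $H/H'\le\varrho_X\le(H+2R)/H'$. Suppose first that $k<\infty$, and let $U$ be the periodic solution for $\Lambda$, as in Section 3. (Its definition and symmetry do not require $r<1/2$.) Define a periodic current $j$ by
$$
j=\sigma_\Lambda\nabla U_1\ \mbox{ for }0<y<H,\qquad j=(1,0)\ \mbox{ for }H+r<y<H'-r,
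$$
and $j=0$ in the rest of the period. It is divergence free, because the lines $y=0$ and $y=H$ are mirrors. Write $\langle\cdot\rangle$ for the mean. The inequality $\sigma|E|^2\ge2j\cdot E-\sigma^{-1}|j|^2$ gives
$$
\sigma^*_{11}(\sigma_X)\ge2\langle j_1\rangle-\langle\sigma_X^{-1}|j|^2\rangle=\frac{\sh H+H'-H-2r}{H'} .
$$
This bound extends to $k=\infty$ by passing to the limit. Let $H,H'\to\infty$ with $H/H'\to\varrho$, and compare with \eqref{mainineq}. \qed

\section{Free space problem and non-periodic arrangements}

In this section $d>0$ is arbitrary. Let $X$ be finite, and let $\sigma$ equal $1$ outside the disks. The polarization tensor $M(\sigma)$ is the symmetric matrix given by
\be\label{pol}
e\cdot M(\sigma)e=\inf_w\int_{\RR^2}\big(\sigma|e+\nabla w|^2-|e|^2\big),
\ee
where $w$ runs over the compactly supported functions in $H^1(\RR^2)$. It measures the energy added by the cluster to a uniform field. It also determines the far field of the solution $u$ to the free space problem:
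\be\label{far}
u(z)=e\cdot z-\frac{Me\cdot z}{2\pi|z|^2}+O(|z|^{-2})\quad\mbox{as }|z|\to\infty ;
\ee
see \cite{AK}.

\begin{thm}\label{free}
For every admissible set $X$ of $N$ points,
\be\label{freeineq}
M(\sigma_X)\le(\sh-1)|\Om_X|\,I\le\frac\pi3(\sh-1)Nd^2\,I .
\ee
The constant $\sh-1$ in the first inequality cannot be lowered.
\end{thm}

\pf Take $w=e\cdot(\Phi(z)-z)$ in \eqref{pol} and use \eqref{cell}. This gives \eqref{freeineq}.

For sharpness it is enough, by monotonicity, to consider $k<\infty$. Let $E$ be the ellipse with semi-axes $1$ and $t$ along the coordinate axes, and let $X_\delta=d\Lambda\cap\delta^{-1}E$. As $\delta\to0$, the conductivities $\sigma_{X_\delta}(\cdot/\delta)$ converge in the sense of homogenization to $\sh$ in $E$ and $1$ outside \cite{JKO}. So $\delta^2M(\sigma_{X_\delta})$ converges to the polarization tensor of $E$ with conductivity $\sh$. Also $\delta^2|\Om_{X_\delta}|\to|E|$. By the formula for ellipses \cite{AK},
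$$
\frac{M_{11}(\sigma_{X_\delta})}{|\Om_{X_\delta}|}\to(\sh-1)\frac{1+t}{1+\sh t}.
$$
Now let $t\to0$. \qed

\medskip
Since \eqref{cell} is local, periodicity can be dropped altogether.

\begin{thm}\label{Hlim}
Let $k<\infty$, let $X_n$ be arbitrary admissible sets, and let $\delta_n\to0$. Suppose that in an open set $D$ the conductivities $\sigma_n=\sigma_{X_n}(\cdot/\delta_n)$ converge in the sense of homogenization to a matrix field $\sigma^*$, and that the indicator functions of $\delta_n\Om_{X_n}$ converge weakly$^*$ to $\varrho$. Then
$$
\sigma^*\le\big(1+(\sh-1)\varrho\big)I\le\sh I\quad\mbox{almost everywhere in }D .
$$
\end{thm}

\pf Let $\Phi_n$ be the map of Proposition \ref{trial} for $X_n$, and let $u_n(z)=\delta_n\,e\cdot\Phi_n(z/\delta_n)$. Let $B$ be a disk with $\overline B\subset D$. Summing \eqref{cell} over the rescaled cells that meet $B$ gives
$$
\int_B\sigma_n|\nabla u_n|^2\le|B|+(\sh-1)|B\cap\delta_n\Om_{X_n}|+O(\delta_n).
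$$
Since $u_n\to e\cdot z$ uniformly, the convergence is also weak in $H^1(B)$. The energy is lower semicontinuous under homogenization \cite[Chapter 5]{JKO}, so
$$
\int_Be\cdot\sigma^*e\le\liminf_{n\to\infty}\int_B\sigma_n|\nabla u_n|^2\le\int_B\big(1+(\sh-1)\varrho\big).
$$
As $B$ and $e$ are arbitrary, the theorem follows. \qed

\medskip
In particular, for $k<\infty$, \eqref{mainineq} holds for every stationary ergodic random admissible set, with $\varrho_X$ equal to the probability that $0\in\Om_X$.

\section{The insulated case}

Passing to conjugate functions turns conductors into insulators. Let $\mathcal J$ be the rotation through $\pi/2$. For conductivities bounded away from $0$ and $\infty$,
\be\label{keller}
\sigma^*(1/\sigma)=\mathcal J^T\sigma^*(\sigma)^{-1}\mathcal J,\qquad M(1/\sigma)=-\mathcal J^TM(\sigma)\mathcal J .
\ee
The first identity is Keller's reciprocity relation \cite{K64,JKO}. The second follows by taking the harmonic conjugate of \eqref{far}. The definitions \eqref{eff} and \eqref{pol} also make sense when $\sigma=0$ in the disks. In that case they are the decreasing limits of their values for positive conductivities. So \eqref{keller} holds for $\sigma=\sigma_X$ with $k=\infty$ as well, with $1/\infty=0$.

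Both $\sigma^*$ and $M$ are monotone in $\sigma$. Theorems \ref{main} and \ref{free} therefore give the following result. It allows conductors and insulators to be mixed, and it allows inclusions of any shape inside the disks.

\begin{thm}\label{insul}
Let $X$ be admissible, and let $\sigma$ be measurable with $1/\sigma_X\le\sigma\le\sigma_X$. If $X$ and $\sigma$ have a common lattice of periods, then
$$
\sh^{-1}I\le\frac1{1+(\sh-1)\varrho_X}\,I\le\sigma^*(\sigma)\le\big(1+(\sh-1)\varrho_X\big)I\le\sh I .
$$
The values $\sh^{-1}$ and $\sh$ are attained by hexagonal arrays with conductivities $1/k$ and $k$. Neither is an eigenvalue of $\sigma^*(\sigma)$ unless $X$ is a hexagonal lattice with spacing $d$. If $X$ is finite, then
$$
-(\sh-1)|\Om_X|\,I\le M(\sigma)\le(\sh-1)|\Om_X|\,I,
$$
and the constant $\sh-1$ is optimal on both sides.
\end{thm}

\end{document}
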